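\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmint}{Theorem}
\newtheorem{corint}[thmint]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Or{\mathrm O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Hyperbolic monodromy groups and root lattices]{Hyperbolic hypergeometric monodromy groups and deep holes in root lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every hyperbolic hypergeometric monodromy group for ${}_nF_{n-1}$ with $n\ge5$ is thin, with the possible exception of nine explicit groups with $n=9$. This proves the conjecture of Fuchs, Meiri and Sarnak that all but finitely many of these groups are thin. We attach a root lattice to each group and use its deep holes to find a half-space of hyperbolic space which an orbit does not enter.
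\end{abstract}
\maketitle

\section{Introduction}

Given $\alpha,\beta\in(\Q\cap[0,1))^n$ with $\alpha_j\ne\beta_k$ for all $j,k$, let $H=H(\alpha,\beta)$ be the monodromy group of the hypergeometric equation
\[
\Big(\prod_{j=1}^n(\vartheta+\beta_j-1)-t\prod_{j=1}^n(\vartheta+\alpha_j)\Big)\phi=0,\qquad \vartheta=t\frac d{dt}.
\]
We assume that the polynomials
\[
P(x)=\prod_{j=1}^n(1-e^{2\pi i\alpha_j}x),\qquad Q(x)=\prod_{j=1}^n(1-e^{2\pi i\beta_j}x)
\]
have integer coefficients, so that $H$ can be conjugated into $\mathrm{GL}_n(\Z)$. Following Fuchs, Meiri and Sarnak \cite{FMS}, we call $H$ \emph{hyperbolic} if $n\ge3$ and $H$ preserves a rational quadratic form $f$ of signature $(n-1,1)$. It is then \emph{arithmetic} or \emph{thin} according as its index in $\Or_f(\Z)$ is finite or infinite. Interchanging $P$ and $Q$, or replacing $x$ by $-x$ in both, does not change $\pm H$. We count groups up to these two operations.

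It is shown in \cite{FMS} that $n$ must be odd, that the six groups with $n=3$ are arithmetic, and that several infinite families are thin. The method there places $H$, up to finite index, in a reflection group which has infinite covolume by theorems of Vinberg \cite{Vin} and Nikulin \cite{Nik}. It requires a path between two given vectors in a ``minimal distance graph'', and for many groups no such path is known. Conjecture~2 of \cite{FMS} asserts that all but finitely many hyperbolic $H(\alpha,\beta)$ are thin, and a footnote suggests that all those with $n\ge5$ may be.

The later progress that we know of concerns small $n$. There are $17$ groups with $n=5$, of which seven are treated in \cite{FMS}. Bajpai and Nitsche \cite{BN} proved that nine more are thin, by a computer-assisted form of the ping-pong argument of Brav and Thomas \cite{BT}. The last is one of a few cases credited to H.~Park in a footnote of \cite{FMS}.

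Write $\Phi_k$ for the $k$th cyclotomic polynomial. Our main result is the following.

\begin{thmint}\label{main}
Let $H(\alpha,\beta)$ be hyperbolic with $n\ge5$. Suppose that it is not one of the nine groups with $n=9$ given by $P=(1+x)^3\Psi$ and $Q=(1-x)\Phi_h$, where
\[
\begin{array}{c|l}
h&\Psi\\ \hline
15&\Phi_{14},\quad \Phi_6\Phi_{10},\quad \Phi_6\Phi_{12}\\
20&\Phi_{14},\quad \Phi_{18},\quad \Phi_6\Phi_{12}\\
24&\Phi_{14},\quad \Phi_{18}\\
30&\Phi_{18}
\end{array}
\]
Then its limit set is a proper subset of $\partial\mathbb H^{n-1}$, and it is thin.
\end{thmint}

\begin{corint}
Conjecture~2 of \cite{FMS} is true. For $n\ne9$, a hyperbolic $H(\alpha,\beta)$ is arithmetic if and only if $n=3$.
\end{corint}

We do not decide the nine groups in the table, so the stronger suggestion of \cite{FMS} remains open for exactly these.

Here is an outline of the proof. The quotient $P/Q$ factors as $\big(\frac{1+x}{1-x}\big)^2F(x)$, where the zeros and poles of $F$ alternate on the unit circle. The Taylor coefficients of $F$ define a root lattice $\Lambda$. In Section~\ref{prelim} we realize $H$, up to sign, on a subspace of codimension at most two in a Lorentzian lattice built from $\Lambda$. There the group acts on a connected graph of null vectors with a single orbit of edges. In Section~\ref{cert} we use congruence conditions to produce hyperplanes none of whose translates meets the basic edge. The whole graph then lies on one side of such a hyperplane. A deep hole of $\Lambda$ supplies the hyperplane for all but six lattices. These six are examined in Section~\ref{thin}. The proof uses no computer calculation, no classification of reflective lattices, and no list of the hyperbolic $(\alpha,\beta)$.

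The factorization of $P/Q$ restates the passage from almost interlacing to interlacing sequences in \cite[\S2.2]{FMS}; see also \cite[\S3.2]{IT}. The link between interlacing and finite reflection groups is due to Beukers and Heckman \cite{BH}. The use of covering radii to study groups acting on Lorentzian lattices goes back to Conway \cite{Con}; see also \cite{All,She}.

\section{Hyperbolic monodromy groups and root lattices}\label{prelim}

\subsection{Setup}

We use three facts from \cite[Proposition~3.3, Theorems~3.5 and~4.5]{BH}.
\begin{itemize}
\item[(i)] If $A,B$ are invertible matrices and $A-B$ has rank one, then $\langle A,B\rangle$ is irreducible if and only if $A$ and $B$ have no common eigenvalue.
\item[(ii)] (Levelt.) If moreover $\det(1-xA)=P$ and $\det(1-xB)=Q$, then $\langle A,B\rangle$ is conjugate to $H$.
\item[(iii)] Let $\alpha_1\le\dots\le\alpha_n$ and $m_j=\#\{k:\beta_k<\alpha_j\}$. The signature $(n_+,n_-)$ of the invariant form satisfies $|n_+-n_-|=\big|\sum_j(-1)^{j+m_j}\big|$.
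\end{itemize}
The group $\Or_f(\Z)$ has finite covolume, so the limit set of each of its finite index subgroups is all of $\partial\mathbb H^{n-1}$. To prove Theorem~\ref{main} it is therefore enough to find an orbit of $H$ in $\mathbb H^{n-1}$ which misses an open half-space. Every proof of thinness below does this.

For a non-isotropic vector $v$ we write $r_v$ for the linear reflection in $v^\perp$.

\begin{lemma}\label{recog}
Let $V$ be a nondegenerate real quadratic space and $B\in\Or(V)$. Let $v$ be a non-isotropic vector whose translates $B^kv$ span $V$. If
\[
1+\sum_{k\ge1}\frac{2(v,B^kv)}{(v,v)}\,x^k=\frac{P(x)}{Q(x)},
\]
then $\dim V=n$ and $\langle B,r_v\rangle$ is conjugate to $H$.
\end{lemma}

\begin{proof}
The left side equals $\det(1-xr_vB)/\det(1-xB)$. An invariant subspace of $V\otimes\mathbb C$ either contains $v$ or is orthogonal to $v$, and so it is everything or zero. By (i) the two determinants are coprime. Hence they equal $P$ and $Q$, and (ii) applies.
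\end{proof}

\subsection{The root lattice}

From now on $H$ is hyperbolic.

\begin{lemma}\label{factor}
The integer $n$ is odd. After interchanging $P$ and $Q$ if necessary,
\begin{equation}\label{PQ}
\frac{P(x)}{Q(x)}=\Big(\frac{1+x}{1-x}\Big)^2F(x),
\end{equation}
where the zeros and poles of $F$ are simple, alternate on the unit circle, and include $1$ and $-1$. Let $N=\deg F$, and let $\epsilon\in\{0,1,2\}$ count how many of the conditions $F(1)=0$ and $F(-1)=\infty$ hold. Then $n=N+2-\epsilon$.
\end{lemma}

\begin{proof}
List the $2n$ roots of $PQ$ in cyclic order, a multiple root filling a block of consecutive positions. This gives a cyclic word in letters $\mathsf P$ and $\mathsf Q$. The integer $j+m_j$ in (iii) is the position of $\alpha_j$. Hence all but one of the letters $\mathsf P$ occupy positions of the same parity, and the same then holds for $\mathsf Q$. Exchanging the two exceptional letters makes the word alternate.

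Complex conjugation induces a reflection of the positions which preserves the word. Since $n-1>1$, it fixes both exceptional positions. A fixed position is the middle of a block of odd length at $1$ or $-1$. We may thus assume that the exceptional $\mathsf Q$ is at $1$ and the exceptional $\mathsf P$ is at $-1$. In particular $n$ is odd.

Exchanging these letters multiplies $P/Q$ by $(1-x)^2/(1+x)^2$. As the new word alternates, the blocks at $\pm1$ have length $1$ or $3$ and all other blocks have length $1$. A block of length $3$ produces one cancellation, and $\epsilon$ is the number of the two blocks at $\pm1$ which have length $1$.
\end{proof}

Interchanging $P,Q$ and also replacing $x$ by $-x$ turns $F$ into the \emph{dual} function $1/F(-x)$. This exchanges the two conditions defining $\epsilon$. \emph{When $\epsilon=1$ we always arrange that $F(1)=0$}, and then $F(-1)=0$ too.

Write $F=P_0/Q_0$ in lowest terms, with $Q_0(x)=\prod_{j=1}^N(1-b_jx)$. Since $F(0)=1$ and $F(1/x)=-F(x)$, we have
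\[
F(x)=\sum_{j=1}^N\rho_j\frac{1+b_jx}{1-b_jx},\qquad \rho_j\in\R,\quad\sum_j\rho_j=1.
\]
On the unit circle $F/i$ is real and changes sign exactly once between consecutive poles. So the $\rho_j$ have the same sign, and they are positive. Put $f_k=2\sum_j\rho_jb_j^k$. Then $f_0=2$ and $F=1+\sum_{k\ge1}f_kx^k$, so the $f_k=f_{-k}$ are integers.

It follows that $\ip{x^i}{x^j}=f_{i-j}$ is a positive definite integral form on
\[
\Lambda=\Z[x]/(Q_0).
\]
Multiplication by $x$ is an isometry $T$ of $\Lambda$, and $\det(1-xT)=Q_0$. Let $u$ be the class of $1$. The vectors $u_k=T^ku$ have norm $2$ and generate $\Lambda$. Hence $\Lambda$ is a root lattice, and $T$ permutes its irreducible components transitively. So $\Lambda=\Lambda_0^{\ell}$ with $\Lambda_0$ of type $A$, $D$ or $E$.

Define $y_k\in\Lambda$ for $k\in\Z$ by $y_0=0$ and $y_{k+1}=Ty_k+u$, so that $y_{k+1}-y_k=u_k$. The integers $\gamma_k=\frac12|y_k|^2$ satisfy $\gamma_{k+1}-2\gamma_k+\gamma_{k-1}=f_k$, with $\gamma_0=0$ and $\gamma_1=1$. Together with \eqref{PQ} this gives
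\begin{equation}\label{gamma}
\sum_{k\ge0}\gamma_kx^k=\frac{xF(x)}{(1-x)^2},\qquad
1+\sum_{k\ge1}(\gamma_{k-1}+2\gamma_k+\gamma_{k+1})x^k=\frac{P(x)}{Q(x)} .
\end{equation}

If $F(1)=0$, then $1-T$ is invertible over $\Q$, and we put $m=(1-T)^{-1}u$. Then $y_k=m-T^km$, so
\[
\ip m{y_k}=\gamma_k=|m|^2-\ip m{T^km}.
\]
Thus $\ip mu=1$ and $m$ lies in the dual lattice $\Lambda^*$. Also $|m|^2$ is the mean value of $\gamma_k$, so
\begin{equation}\label{mnorm}
|m|^2=\lim_{x\to1}\frac{F(x)}{1-x}.
\end{equation}
If $F(-1)=\infty$, we let $m'$ be the vector with $Tm'=-m'$ and $\ip{m'}u=1$. Exactly $\epsilon$ of the vectors $m,m'$ are defined.

\subsection{The quadratic form}

Let $L=\Z\xi\oplus\Z\eta\oplus\Lambda$, with the form of signature $(N+1,1)$ given by
\[
(w,w)=2|\lambda|^2-2ab\qquad\text{for } w=a\xi+b\eta+\lambda .
\]
For $y\in\Lambda$ put $[y]=|y|^2\xi+\eta+y$. Then $[0]=\eta$ and $([y],[y'])=-|y-y'|^2$. The formulas
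\[
B\xi=\xi,\qquad B\eta=[u],\qquad B\lambda=T\lambda+2\ip{T\lambda}u\,\xi
\]
define an isometry of $L$ with $B[y]=[Ty+u]$. The vector
\[
v=[y_0]+[y_1]=2\xi+2\eta+u
\]
satisfies $(v,v)=-4$ and $(v,L)\subset2\Z$. So the Cartan involution
\[
\sigma=-r_v:\ w\longmapsto-w-\tfrac12(w,v)v
\]
preserves $L$. Note that $\sigma\xi=v-\xi$ and $\sigma\eta=[u]=B\eta$.

Let $\Gamma=\langle B,\sigma\rangle$, and let $V\subset L\otimes\R$ be the span of the $B^kv$. This subspace is invariant under $\Gamma$. It is nondegenerate because it contains a vector of negative norm.

\begin{prop}\label{model}
We have $\dim V=n$, and $\pm\Gamma|_V$ is conjugate to $\pm H$. An orthogonal basis of $V^\perp$ is given by those of
\[
z=\eta+m,\qquad z'=\xi+m'
\]
which are defined. The group $\Gamma$ fixes each of them up to sign.
\end{prop}

\begin{proof}
Since $B^kv=[y_k]+[y_{k+1}]$, we have $(v,B^kv)=-2(\gamma_{k-1}+2\gamma_k+\gamma_{k+1})$. The first assertion follows from \eqref{gamma} and Lemma~\ref{recog}. It gives $\dim V^\perp=N+2-n=\epsilon$. Finally $Bz=z$, $Bz'=-z'$ and $(z,v)=(z',v)=0$, which proves the rest.
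\end{proof}

\section{A certificate for thinness}\label{cert}

\subsection{A graph of null vectors}

\begin{lemma}\label{sign}
Suppose that $w\in L\otimes\R$ has a projection to $V$ of positive norm, and that
\begin{equation}\label{nocross}
(gw,\xi)(gw,\eta)>0\qquad\text{for all }g\in\Gamma .
\end{equation}
Then $H$ is thin.
\end{lemma}

\begin{proof}
The group $\Gamma$ is generated by $B$, which fixes $\xi$, and $\sigma B$, which fixes $\eta$. Hence the graph with edges $\{g\xi,g\eta\}$, $g\in\Gamma$, is connected. By \eqref{nocross} the function $(w,\cdot)$ has constant sign on its vertices. Since $v=\xi+\sigma\xi$, it has constant sign on $\Gamma v\subset V$. So this orbit lies on one side of the hyperplane of $\mathbb H^{n-1}$ defined by the projection of $w$.
\end{proof}

For $w=a\xi+b\eta+\lambda$ we have $(w,\xi)(w,\eta)=ab$. If $w\in L$ has norm $2$, then $ab=|\lambda|^2-1$, which is positive unless $\lambda=0$. Therefore
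\begin{equation}\label{roots}
\text{a vector $w\in L$ of norm $2$ satisfies \eqref{nocross} unless }\pm(\xi-\eta)\in\Gamma w .
\end{equation}

For $\nu\in\Lambda\otimes\R$ put $w_\nu=\xi+\eta+\nu$ and
\[
\Delta(\nu)=\frac{(1-2\ip\nu m)^2}{|m|^2}+\frac{(1-2\ip\nu{m'})^2}{|m'|^2},
\]
where a term is omitted if its vector is not defined. By Proposition~\ref{model}, the projection of $w_\nu$ to $V$ has norm $2|\nu|^2-2-\frac12\Delta(\nu)$. This is positive exactly when
\begin{equation}\label{space}
\Delta(\nu)<4(|\nu|^2-1).
\end{equation}

\begin{prop}\label{criteria}
Each of the following conditions implies that $H$ is thin.
\begin{itemize}
\item[(a)] Some $\nu\in\frac12\Lambda^*$ which is shortest in $\nu+\Lambda$ satisfies \eqref{space}.
\item[(b)] $\epsilon=1$ and $|m|^2>\frac94$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We have $L^*=\Z\xi\oplus\Z\eta\oplus\frac12\Lambda^*$, so $L^*/L=\frac12\Lambda^*/\Lambda$. On this quotient $B$ acts as $T$. The involution $\sigma$ acts as $-r_u$, because for $\lambda\in\frac12\Lambda^*$
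\[
\sigma\lambda=-r_u\lambda-2\ip\lambda u(\xi+\eta+u).
\]
So if $gw_\nu=a\xi+b\eta+\nu'$ with $g\in\Gamma$, then $\nu'+\Lambda$ is the image of $\nu+\Lambda$ under an isometry of $\Lambda$. Hence $|\nu'|\ge|\nu|$. Comparing norms gives $ab=|\nu'|^2-|\nu|^2+1>0$, and Lemma~\ref{sign} applies.

(b) Take $\nu=-u$. Then $w_\nu\in L$ has norm $2$, and \eqref{space} reads $9/|m|^2<4$. The quantity $|(w,z)|$ is constant on orbits of $\Gamma$. It equals $3$ for $w_\nu$ and $1$ for $\pm(\xi-\eta)$. Now use \eqref{roots} and Lemma~\ref{sign}.
\end{proof}

\subsection{Deep holes}

Let $d=d(\Lambda)$ be the covering radius of $\Lambda$. By a \emph{deep hole} we mean a vector $\nu$ of length $d$ which is shortest in $\nu+\Lambda$. We recall from \cite[Chapter~4]{CS} that $d^2$ is additive in orthogonal sums, and that
\[
d^2(A_j)=\frac{\lfloor(j+1)^2/4\rfloor}{j+1},\quad d^2(D_j)=\frac j4,\quad d^2(E_6)=\frac43,\quad d^2(E_7)=\frac32,\quad d^2(E_8)=1,
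\]
where $j\ge4$ for $D_j$. The deep holes of $E_8$ are the halves of its vectors of norm $4$. For the other irreducible lattices they are the minuscule weights of length $d$. In all cases they lie in $\frac12\Lambda^*$, and each root has inner product $1$ with one of them. Put
\[
\kappa=\begin{cases}1/2&\text{if }\Lambda_0=A_1\text{ or }A_3,\\ 1/3&\text{if }\Lambda_0\text{ is any other }A_j,\\ 1/4&\text{if }\Lambda_0\text{ is of type $D$ or $E$.}\end{cases}
\]

\begin{lemma}\label{average}
There is a probability distribution on the deep holes $\nu$ of $\Lambda$ with $\ip\nu u=1$ such that
\[
\mathbb E\,\ip{\nu-\tfrac u2}{t}^2\le\kappa|t|^2\qquad\text{for all }t\in\Lambda\otimes\R .
\]
\end{lemma}

\begin{proof}
We choose the $\ell$ components of $\nu-\frac u2$ independently, each with mean zero. It is then enough to prove the bound in one component. Let $d_0$, $N_0$ and $W$ be the covering radius, rank and Weyl group of $\Lambda_0$.

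In a component not containing $u$, take the uniform distribution on the $W$-orbit of a deep hole. By irreducibility the bound holds with constant $d_0^2/N_0$, and this is at most $\kappa$.

Now consider the component containing $u$. For $D_j$ take $u=e_1+e_2$ and $\nu=\frac12(1,1,\pm1,\dots,\pm1)$ with independent signs. The constant is $\frac14$. In the other cases, fix a deep hole with $\ip\nu u=1$, and take the uniform distribution on its orbit under the stabilizer of $u$ in $\pm W$. This stabilizer contains $-r_u$, so $\nu-\frac u2\in u^\perp$ has mean zero.

For type $E$ the stabilizer acts irreducibly on $u^\perp$, and the constant is $(d_0^2-\frac12)/(N_0-1)\le\frac16$. For $A_1$ we have $\nu=\frac u2$. For $A_j$ with $j\ge2$, the space $u^\perp$ is the sum of $A_{j-2}\otimes\R$ and a line fixed by $W(A_{j-2})$. The projection of $\nu$ to the line has norm $d^2(A_j)-d^2(A_{j-2})-\frac12\le\frac16$. If $j\ge3$, its projection to the first summand is a deep hole of $A_{j-2}$. This contributes the constant $d^2(A_{j-2})/(j-2)$, which is $\frac12$ for $j=3$ and at most $\frac13$ for $j\ge4$.
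\end{proof}

When $\ip\nu u=1$ we have
\[
1-2\ip\nu m=-2\ip{\nu-\tfrac u2}{m-\tfrac u2},\qquad |m-\tfrac u2|^2=|m|^2-\tfrac12 ,
\]
and the same holds for $m'$. So Lemma~\ref{average} gives
\begin{equation}\label{mean}
\mathbb E\,\Delta(\nu)\le4\kappa\Big(1-\frac1{2|m|^2}\Big)+4\kappa\Big(1-\frac1{2|m'|^2}\Big),
\end{equation}
with undefined terms omitted. The right side is $0$ if $\epsilon=0$, and is less than $4\epsilon\kappa$ otherwise. Proposition~\ref{criteria}(a) now yields the following.

\begin{corol}\label{holes}
If $d>1$ and $\epsilon\kappa\le d^2-1$, then $H$ is thin.
\end{corol}

\section{Thin groups}\label{thin}

In this section $n\ge5$, and we prove Theorem~\ref{main}.

\subsection{Reduction to six lattices}

\begin{prop}\label{six}
The group $H$ is thin unless $(\Lambda,\epsilon)$ is one of
\[
(A_3,0),\quad (A_4,1),\quad (D_4,1),\quad (A_5,2),\quad (D_5,2),\quad (E_8,1).
\]
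The first five have $n=5$ and the last has $n=9$.
\end{prop}

\begin{proof}
Since $\epsilon\kappa\le1$, Corollary~\ref{holes} applies whenever $d^2\ge2$. We have $N\ge3$, so the lattices $\Lambda_0^\ell$ which remain are
\[
\begin{array}{c|ccccccccccccc}
\Lambda&A_1^3&A_2^2&A_3&A_4&A_5&A_6&D_4&D_5&D_6&D_7&E_6&E_7&E_8\\ \hline
d^2&\frac32&\frac43&1&\frac65&\frac32&\frac{12}7&1&\frac54&\frac32&\frac74&\frac43&\frac32&1
\end{array}
\]
As $n=N+2-\epsilon$ is odd and at least $5$, we have $\epsilon=1$ if $N$ is even, $\epsilon=0$ if $N=3$, and $\epsilon\in\{0,2\}$ otherwise. The hypotheses of Corollary~\ref{holes} hold for all of these pairs except the six listed.
\end{proof}

\subsection{The lattices $A_3$, $A_4$, $A_5$ and $D_5$}

Here $n=5$. The possible $F$ are found by listing the alternating products of distinct cyclotomic polynomials of degree at most four.

\smallskip
\noindent\textbf{Case $\epsilon=0$.} Up to duality $F$ is
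\[
\frac{1+x^3}{1-x^3}\qquad\text{or}\qquad\frac{(1+x)(1+x^2)}{1-x^3}.
\]
The first has $\Lambda=A_1^3$ and is covered by Proposition~\ref{six}. For the second, $u_3=u_0$ and $f_1=f_2=1$. So $y_4=y_3+y_1$ and
\[
[y_4]=[y_3]+[y_1]-[y_0]+8\xi .
\]
The vectors $\xi,[y_0],\dots,[y_3]$ form a basis of $L$. Let $\psi:L\to\Z/8\Z$ be the coefficient of $\xi$ in this basis. The displayed relation shows that $\psi\circ B=\psi$. Since $\psi(v)=0$, we also have $\psi\circ\sigma=-\psi$. The vector
\[
w_{-u}=3\xi+2[y_0]-[y_1]
\]
has norm $2$ and $\psi(w_{-u})=3$, whereas $\psi(\xi-\eta)=1$. As $V=L\otimes\R$, it follows from \eqref{roots} and Lemma~\ref{sign} that $H$ is thin.

\smallskip
\noindent\textbf{Case $\epsilon=2$.} Up to duality $F$ is one of
\[
\frac{1-x^5}{1+x^5},\qquad\frac{(1-x)(1-x^5)}{1-x^6},\qquad\frac{(1-x^a)(1+x^{5-a})}{1+x^5}\quad(a=1,3).
\]
The first has $\Lambda=A_1^5$ and is covered by Proposition~\ref{six}.

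The second has $\Lambda=A_5$, with $Te_i=e_{i+1}$ for $i\in\Z/6\Z$ and $u=e_0-e_1$. Here $m=e_0-\frac16\sum e_i$ and $m'=\frac12\sum(-1)^ie_i$. The deep hole $\nu=\frac12(1,-1,1,1,-1,-1)$ has $\Delta(\nu)=0$, while $4(|\nu|^2-1)=2$.

The last two have $\Lambda=D_5$, with $Te_i=e_{i+1}$, $e_{i+5}=-e_i$ and $u=e_0-e_a$. Here $m=e_0+\dots+e_{a-1}$ and $m'=\frac12(1,-1,1,-1,1)$. The deep hole $\nu=\frac12(1,-1,1,1,-1)$ has $\ip\nu m=\frac12$ and $\ip\nu{m'}=\frac14$. So $\Delta(\nu)=\frac15$, while $4(|\nu|^2-1)=1$. Proposition~\ref{criteria}(a) applies to all three groups.

\smallskip
\noindent\textbf{Case $\Lambda=A_4$.} Here $\epsilon=1$ and $4(d^2-1)=\frac45$. By Proposition~\ref{criteria}(b) we may assume $|m|^2\le\frac94$. Since $m\in A_4^*$, this leaves $|m|^2\in\{\frac45,\frac65,2\}$. In the first two cases \eqref{mean} gives $\mathbb E\,\Delta(\nu)\le\frac79<\frac45$. In the third $m$ is a root, and a deep hole orthogonal to it has $\Delta(\nu)=\frac12$. Again Proposition~\ref{criteria}(a) applies.

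\subsection{The lattice $D_4$}\label{D4}

Since $d(D_4)=1$, deep holes are of no use here. We use a congruence modulo $4$ instead.

Put $\mu=|m|^2$. By Proposition~\ref{criteria}(b) we may assume $\mu\in\{1,2\}$. We have $P_0=(1-x^2)\Phi_b$ with $b\in\{3,4,6\}$. As $\Or(D_4)$ has no element of order $5$, alternation leaves $Q_0\in\{\Phi_8,\Phi_{12},\Phi_3\Phi_6\}$, the last only with $b=4$. By \eqref{mnorm}, $\mu=2\Phi_b(1)/Q_0(1)$. The function $(1-x^4)/(1+x^4)$ has $\Lambda=A_1^4$, so two cases remain:
\[
\text{(I)}\quad F=\frac{(1-x^2)\Phi_6}{\Phi_8},\ \ \mu=1;\qquad\qquad
\text{(II)}\quad F=\frac{(1-x^2)\Phi_6}{\Phi_{12}},\ \ \mu=2 .
\]
Let $r_k=-T^km$ and $p=r_0+r_1$. Then $u=r_1-r_0$ and $\ip{r_0}{r_k}=\mu-\gamma_k$. Computing $\gamma_k$ from \eqref{gamma}, we find the following coordinates, in which $\Lambda$ is the usual $D_4\subset\Z^4$.
\begin{itemize}
\item[(I)] $r_0,\dots,r_3$ is the standard basis of $\Z^4$, and $r_4=-r_0$.
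\item[(II)] $r_0=(1,1,0,0)$, $r_1=(1,0,1,0)$, $r_2=(1,0,0,1)$, $r_3=(0,0,1,1)$, and $r_4=r_2-r_0$.
\end{itemize}

In this subsection we work in the orthogonal sum $\R o\oplus\R^4$, with $(o,o)=-\mu$ and the Euclidean form on $\R^4$. We put $B=1\oplus T$ and $v=2o+p$. Then
\[
(v,B^kv)=-(\gamma_{k-1}+2\gamma_k+\gamma_{k+1}),
\]
and the $B^kv$ span because $T$ has no eigenvalue $\pm1$. By Lemma~\ref{recog}, $H=\langle B,C\rangle$ with $C=r_v$. For $w=ao+\lambda$ we have
\begin{equation}\label{C}
Cw=(a+2s)o+\lambda+sp,\qquad s=\ip\lambda p-2\mu a .
\end{equation}
So $H$ preserves the lattice $M$, where $M=2\Z o\oplus D_4$ in case (I) and $M=\Z o\oplus D_4^*$ in case (II). It also preserves the parity of $a$.

Put $J=(T-1)(T+1)^{-1}$, so that $Jp=u$. For $w=ao+\lambda\in M$ define
\[
\theta(w)=J\lambda\bmod 4D_4 .
\]

\begin{lemma}\label{theta}
We have $\theta(Bw)=T\theta(w)$ and $\theta(Cw)=r_u\theta(w)$.
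\end{lemma}

\begin{proof}
The first identity is clear. For the second, note that the adjoint $J^*$ satisfies $1+J^*J=4(1+T)^{-1}(1+T^{-1})^{-1}$. Hence $p+J^*u=4t$, where $t=(1+T)^{-1}r_1$. In case (I), $t=\frac12(1-T+T^2-T^3)r_1\in D_4^*$. In case (II), $t=(T^2-T^3)r_1\in D_4$. In both cases $\ip\lambda t\in\Z$ and $\mu a$ is even. Therefore
\[
J(\lambda+sp)-r_uJ\lambda=(s+\ip{J\lambda}u)\,u=(4\ip\lambda t-2\mu a)\,u\in4D_4 .\qedhere
\]
\end{proof}

Let $G=\langle T,r_u,-1\rangle\subset\Or(D_4)$ and $\sigma=-C$. By the lemma, $\theta$ maps each orbit of $\langle B,\sigma\rangle$ in $M$ into one orbit of $G$. The map $B$ preserves the coordinate $a$. By \eqref{C}, $\sigma$ replaces it by
\[
a'=(4\mu-1)a-2\ip\lambda p .
\]
In each case we give a vector $w_*\in M$ of positive norm, with $a>0$, such that $a>0$ implies $a'>0$ on its orbit. Then $a>0$ on the whole orbit. So $(w_*,go)<0$ for all $g\in\langle B,\sigma\rangle$, and $H$ is thin.

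\smallskip
\noindent\textbf{Case (I).} Here $J=T-T^2+T^3$, and $G$ consists of signed permutations. Take
\[
w_*=4o+(1,1,4,0),
\]
of norm $2$. Then $\theta(w_*)=(3,-3,0,4)\equiv(3,1,0,0)$.

We claim that the orbit of $w_*$ contains no vector with $a=0$. Such a vector would be a root of $D_4$, hence a $T$-translate of $r_0+r_1$, $r_1-r_0$ or $r_0+r_2$. Under $J$ these three go to
\[
(-1,1,0,0),\qquad(-1,-1,2,-2),\qquad(1,0,-1,2).
\]
No signed permutation of these is congruent to $(3,1,0,0)$ modulo $4D_4$. Indeed the last two have a coordinate which is $2$ modulo $4$. For the first, the difference would be a nonzero vector of length at most $\sqrt{10}+\sqrt2$, whereas the minimum length in $4D_4$ is $4\sqrt2$. This proves the claim.

Now let $w$ be in the orbit with $a>0$. Then $a$ is even, $|\lambda|^2=a^2+2$, and $\ip\lambda p\le\sqrt{2a^2+4}$. If $a\ge4$, this gives $2\ip\lambda p\le3a$. If $a=2$, it gives $\ip\lambda p\le3$ by integrality. So $a'\ge0$, and $a'\ne0$ by the claim.

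\smallskip
\noindent\textbf{Case (II).} Here $p=(2,1,1,0)$ and
\[
J=1-2T^2+2T^3=\begin{pmatrix}0&-1&1&-1\\1&0&-3&1\\-1&3&0&1\\1&-1&-1&0\end{pmatrix}.
\]
Take
\[
w_*=o+(0,1,-1,1),
\]
of norm $1$. Then $\theta(w_*)=(-3,4,4,0)\equiv(-3,0,0,0)$. So on the orbit of $w_*$ we have $\theta(w)\equiv3\omega$ for some unit vector $\omega\in D_4^*$.

Let $w$ be in the orbit with $a>0$. Then $a$ is odd, $|\lambda|^2=2a^2+1$, and $\ip\lambda p\le\sqrt{12a^2+6}$. If $a\ge5$, this gives $2\ip\lambda p<7a$. If $a=3$, it gives $\ip\lambda p\le10$ by integrality. If $a=1$, it gives $\ip\lambda p\le4$. So $a'>0$ unless $a=1$ and $\ip\lambda p=4$.

In that event $p-\lambda$ is a unit vector of $D_4^*$ whose inner product with $p$ is $2$. Thus $\lambda$ is $(1,1,1,0)$, $\frac12(3,1,1,1)$ or $\frac12(3,1,1,-1)$, and $J\lambda$ is respectively
\[
(0,-2,2,-1),\qquad\tfrac12(-1,1,1,1),\qquad\tfrac12(1,-1,-1,1).
\]
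None of these is congruent to a vector $3\omega$ modulo $4D_4$. For the first, $3\omega$ would be integral and so would have three zero coordinates. For the other two, the difference would be a nonzero vector of length at most $4$. Hence $a'>0$. This completes the proof for $n=5$.

\begin{remark}
Group (I) is the case $n=5$ of \cite[Theorem~1(ii)]{FMS}. However, the lattices spanned by the $B^kv$ in cases (I) and (II) are $\langle-16\rangle\oplus D_4$ and $\langle-8\rangle\oplus D_4$. Both are on Nikulin's list of lattices whose $2$-reflections generate a subgroup of finite index (see \cite[\S3.1]{FMS}). So the certificate of \cite{FMS} does not seem to apply to these two groups, and we have not relied on it.
\end{remark}

\subsection{The lattice $E_8$}

Now $\Lambda=\Lambda^*=E_8$ and $\epsilon=1$. Since $m\in\Lambda$, Proposition~\ref{criteria}(b) shows that $H$ is thin unless $|m|^2=2$. It remains to list the groups with $|m|^2=2$.

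The lattice $(1-T)\Lambda$ contains $u$ and hence all $u_k$, so $Q_0(1)=1$. The vector $t=(1+T)^{-1}u$ satisfies
\[
\ip tu=\tfrac12|t+Tt|^2=1,\qquad\ip t{u_k}+\ip t{u_{k-1}}=\ip u{u_k}\in\Z .
\]
So $t\in\Lambda^*=\Lambda$, and in the same way $Q_0(-1)=1$. Since $Q_0$ is a product of distinct cyclotomic polynomials and has degree $8$, it follows that $Q_0=\Phi_h$ with $h\in\{15,20,24,30\}$.

Write $P_0=(1-x^2)\Psi$, with $\Psi$ of degree $6$. By \eqref{mnorm}, $\Psi(1)=1$. So $\Psi$ is one of $\Phi_{14}$, $\Phi_{18}$, $\Phi_6\Phi_{10}$ and $\Phi_6\Phi_{12}$. Among the sixteen pairs $(h,\Psi)$, the roots of $P_0$ and $Q_0$ alternate for exactly the nine in Theorem~\ref{main}. By \eqref{PQ} we then have $P=(1+x)^3\Psi$ and $Q=(1-x)\Phi_h$. This completes the proof of Theorem~\ref{main}.\qed

\begin{remark}
For these nine groups both parts of Proposition~\ref{criteria} fail, since $d=1$ and $|m|^2=2$. In the model of Section~\ref{D4}, the vectors $B^kv$ span $\langle-8\rangle\oplus E_8$. This is the sum of a hyperbolic plane and $A_7$, which is also on Nikulin's list. We do not settle whether these groups are thin.
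\end{remark}

\begin{thebibliography}{FMS}

\bibitem[Al]{All} D.~Allcock, \emph{New complex- and quaternion-hyperbolic reflection groups}, Duke Math. J. \textbf{103} (2000), 303--333.

\bibitem[BN]{BN} J.~Bajpai and M.~Nitsche, \emph{Thin monodromy in $\mathrm O(5)$}, Ann. Math. Qu\'ebec (2024), arXiv:2204.11770.

\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

\bibitem[BT]{BT} C.~Brav and H.~Thomas, \emph{Thin monodromy in $\mathrm{Sp}(4)$}, Compos. Math. \textbf{150} (2014), 333--343.

\bibitem[Co]{Con} J.~H.~Conway, \emph{The automorphism group of the $26$-dimensional even unimodular Lorentzian lattice}, J. Algebra \textbf{80} (1983), 159--163.

\bibitem[CS]{CS} J.~H.~Conway and N.~J.~A.~Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem[FMS]{FMS} E.~Fuchs, C.~Meiri and P.~Sarnak, \emph{Hyperbolic monodromy groups for the hypergeometric equation and Cartan involutions}, J. Eur. Math. Soc. \textbf{16} (2014), 1617--1671, arXiv:1305.0729.

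\bibitem[IT]{IT} K.~Iwasaki and Y.~Takada, \emph{Hypergeometric groups and dynamics on K3 surfaces}, arXiv:2003.13943.

\bibitem[Ni]{Nik} V.~V.~Nikulin, \emph{Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by $2$-reflections. Algebrogeometric applications}, J. Soviet Math. \textbf{22} (1983), 1401--1475.

\bibitem[Sh]{She} A.~Sheydvasser, \emph{Generating hyperbolic isometry groups by elementary matrices}, arXiv:2109.05054.

\bibitem[Vi]{Vin} E.~B.~Vinberg, \emph{The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}, Trans. Moscow Math. Soc. \textbf{47} (1985), 75--112.

\end{thebibliography}

\end{document}
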